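\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\mc}{\mathcal}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\S}{\mathbb{S}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title[Nonuniqueness beyond blowup]{Point singularities and the loss of uniqueness beyond blowup for supercritical wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study co-rotational wave maps from $(1+d)$-dimensional Minkowski space into the $d$-sphere for $3\leq d\leq 6$. We construct smooth, compactly supported initial data that admit an infinite-dimensional set of global solutions. Each of these solutions is smooth except at one spacetime point, conserves energy, scatters, and is a strong limit of globally smooth wave maps whose data converge in $C^\infty$. Thus, in general, neither regularity nor approximation by smooth solutions singles out a continuation beyond blowup. In contrast, we prove that an energy-conserving continuation with a point singularity is unique if it obeys the self-similar gradient bound.
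\end{abstract}

\maketitle

\section{Introduction}
\noindent A map $U:\R^{1,d}\to\S^d\subset\R^{d+1}$ is a wave map if
\begin{equation}\label{eq:wm}
(\partial_t^2-\Delta)U=\left(|\nabla U|^2-|\partial_tU|^2\right)U.
\end{equation}
It is called co-rotational if $U(t,x)=(\frac{x}{|x|}\sin\psi(t,|x|),\cos\psi(t,|x|))$. For such maps Eq.~\eqref{eq:wm} becomes
\begin{equation}\label{eq:psi}
\left(\partial_t^2-\partial_r^2-\frac{d-1}{r}\partial_r\right)\psi+\frac{f(\psi)}{r^2}=0,\qquad f(\psi):=\mu\sin(2\psi),\quad\mu:=\frac{d-1}{2},
\end{equation}
and the energy is a multiple of
\[ \int_0^\infty\left[\tfrac12(\partial_t\psi)^2+\tfrac12(\partial_r\psi)^2+\mu\frac{\sin^2\psi}{r^2}\right]r^{d-1}dr. \]

For $d\geq3$ the equation is energy-supercritical and smooth solutions may break down. The basic example for $d=3$ is the self-similar solution of Shatah \cite{Sha88} and Turok-Spergel \cite{TurSpe90},
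\[ \psi^*(t,r)=2\arg(-t+ir). \]
This formula also makes sense after the blowup time $t=0$, and it defines a wave map that is smooth everywhere except at the origin of spacetime \cite{BizChmTab00,BieDonSch21}. Biernat-Donninger-Sch\"orkhuber \cite{BieDonSch21} controlled small perturbations of $\psi^*$ almost up to the Cauchy horizon of the singularity. They asked whether such solutions can be continued past the blowup in a well-defined way. We address this question for general smooth data.

Global weak solutions always exist \cite{Sha88}, so the problem is to choose one. Conservation of energy is not enough for this. If one replaces $\psi^*$ in the cone $\{r<t\}$ by $\pi+2\arctan(r/t)$, one obtains a second weak solution with the same past, and it obeys the local energy identity. However, this competitor has a kink along the horizon $\{r=t\}$ and is easily discarded. Two much stronger selection principles suggest themselves.
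\begin{itemize}
\item Is a continuation unique if it is smooth away from the blowup point?
\item Is a continuation unique if it is a limit of globally smooth solutions?
\end{itemize}
We show that uniqueness fails even if both conditions are imposed.

\subsection{Statement of the main result}
Let $n:=d+2$ and $u(t,x):=\psi(t,|x|)/|x|$ for $x\in\R^n$. Then Eq.~\eqref{eq:psi} is equivalent to
\begin{equation}\label{eq:u}
(\partial_t^2-\Delta)u=F(u,x):=\mu\,\frac{2|x|u-\sin(2|x|u)}{|x|^3}
\end{equation}
on $\R^{1,n}$. If $u$ is smooth and radial, the associated map $U$ is smooth. We write $u[t]:=(u(t,\cdot),\partial_tu(t,\cdot))$ and $\partial:=(\partial_t,\nabla)$. We say that $u$ \emph{scatters} if $\|\partial(u-u_+)(t,\cdot)\|_{H^n(\R^n)}\to0$ as $t\to\infty$ for some free wave $u_+$. Data are prescribed at $t=-1$ and the singularity will be at the origin.

\begin{definition}\label{def:adm}
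Let $\Omega:=([-1,\infty)\times\R^n)\setminus\{(0,0)\}$ and let $(u_0,u_1)\in C_c^\infty(\R^n)^2$ be radial. A radial function $u\in C^\infty(\Omega)$ is an \emph{admissible continuation} of $(u_0,u_1)$ if the following holds.
\begin{enumerate}
\item The function $u$ solves Eq.~\eqref{eq:u} in $\Omega$, satisfies $u[-1]=(u_0,u_1)$, and scatters.
\item There exist radial scattering solutions $u^{(j)}\in C^\infty([-1,\infty)\times\R^n)$, with data supported in a common ball, such that $u^{(j)}\to u$ in $C^\infty_{\mathrm{loc}}(\Omega)$. In particular, $u^{(j)}[-1]\to(u_0,u_1)$ in $C^\infty$. Furthermore, the associated wave maps satisfy
\[ \lim_{j\to\infty}\ \sup_{-1\leq t\leq T}\|\partial U^{(j)}(t,\cdot)-\partial U(t,\cdot)\|_{L^2(\R^d)}=0\quad\text{for all }T>0. \]
\end{enumerate}
\end{definition}

By the strong convergence in (2), the map $U$ solves Eq.~\eqref{eq:wm} in the sense of distributions across the origin. For the same reason its energy-momentum tensor is divergence free and its energy is constant.

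\begin{theorem}\label{thm:main}
Let $3\leq d\leq6$. There exist radial data $(u_0,u_1)\in C_c^\infty(\R^n)^2$ with the following properties.
\begin{enumerate}
\item The solution of Eq.~\eqref{eq:u} with $u[-1]=(u_0,u_1)$ is smooth for $-1\leq t<0$ and blows up at the origin, with $\partial_r\psi(t,0)=e^{1/t^2}$.
\item The set $\mc U$ of admissible continuations of $(u_0,u_1)$ is infinite-dimensional. More precisely, for every $k\in\N$ there exist $\tau>0$ and a bounded linear map $\Lambda:L^2(\R^n)^2\to\R^k$ such that $\{\Lambda u[\tau]:u\in\mc U\}$ contains an open ball.
\end{enumerate}
\end{theorem}

\begin{remark}
By finite speed of propagation, all elements of $\mc U$ coincide for $t\leq|x|$. Hence they agree to infinite order along the Cauchy horizon. By uniqueness for smooth data at positive times, any two of them differ in every neighborhood of the origin.
\end{remark}

The next result shows that this phenomenon cannot occur at the self-similar rate.

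\begin{theorem}\label{thm:uniq}
Let $d\geq3$ and let $U,\widetilde U$ be smooth co-rotational wave maps on $(0,1]\times\B^d_2$ that coincide for $|x|\geq t$. Suppose that for all $t\in(0,1]$,
\[ \|\partial\widetilde U(t,\cdot)\|_{L^2(\B_t^d)}\leq\|\partial U(t,\cdot)\|_{L^2(\B_t^d)}\qquad\text{and}\qquad\|\partial U(t,\cdot)\|_{L^\infty(\B_t^d)}\lesssim t^{-1}. \]
Then $\widetilde U=U$.
\end{theorem}

No pointwise bound is imposed on $\widetilde U$. The first hypothesis holds, with equality, if both maps continue the same solution and obey the local energy identity. In particular, $\psi^*$ is the only co-rotational continuation of its own past that conserves energy and is smooth away from the origin. Thus, the first selection principle does work in the standard example, and Theorem \ref{thm:main} shows that it fails in general.

\subsection{Discussion}
The data in Theorem \ref{thm:main} lie in the $C^\infty$ closure of the set of data with globally smooth evolution. The flow has no continuous extension to this closure, not even with values in distributions. Furthermore, consider any regularization of Eq.~\eqref{eq:wm} that converges whenever the exact solution is smooth. By a diagonal argument it produces every element of $\mc U$, provided one allows errors in the data that tend to zero in $C^\infty$. We emphasize that our data are special. We make no claim about generic data, for which blowup is expected to be governed by $\psi^*$ if $d=3$ \cite{BizChmTab00}.

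The proof uses the regular static solution $Q$ of Eq.~\eqref{eq:psi}. For $3\leq d\leq6$ it has infinitely many unstable modes, and those of $Q(r/\lambda)$ grow at rates $\kappa_i/\lambda$. We first construct solutions that are close to $Q(r/\lambda)$ near the center, where
\[ \lambda=\exp\left(-\frac{1}{t^2+\epsilon^2}\right). \]
The instability makes it impractical to do this by evolving in time. Instead, we prescribe $\partial_r\psi(t,0)$ and evolve in $r$. In this direction $Q$ converges to a sink and its tail decays like a power of $\lambda/r$. Every positive power of $\lambda$ is a smooth function of $(t,\epsilon)$, and so the solutions remain smooth for $r>0$ as $\epsilon\to0$. We also switch off $\partial_r\psi(t,0)$ at a later time, which forces the solutions to disperse.

Then we exploit the instability. Near $t=0$, a perturbation in the direction of an unstable mode is amplified by a factor $\exp(c\int\lambda^{-1}dt)$, which tends to infinity as $\epsilon\to0$. A perturbation of prescribed size at a positive time therefore originates from a perturbation of the data that disappears in the limit. The amplification beats every power of $\lambda$, so the limiting perturbation is smooth everywhere.

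\subsection{Related work}
Nonuniqueness of weak wave maps was found by Shatah and Tahvildar-Zadeh \cite{ShaTah94}, see also \cite{ShaStr98}, and studied further by Germain \cite{Ger08,Ger09} and Widmayer \cite{Wid15}. These examples are built from self-similar solutions and singular harmonic maps, like the kinked continuation above. At least one of the competing solutions fails to be smooth along a line or a lightcone. The proof of Theorem \ref{thm:uniq} ends with a relative energy argument of the kind used by Struwe \cite{Str99} for weak-strong uniqueness.

The stability of self-similar blowup is established in \cite{Don11,CosDonGlo17,BieDonSch21,Glo22,DonOst24} and, without symmetry, in \cite{DonMos26}. Kadar-Kehrberger \cite{KadKeh26} reach the Cauchy horizon for a large class of isolated singularities and extend across it weakly and nonuniquely. Bonk-Donninger \cite{BonDon26} prove the stability of the explicit self-similar solution inside forward lightcones.

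The idea of turning an instability at small scales into nonuniqueness is due to Jia-\v Sver\'ak \cite{JiaSve15} and Vishik \cite{Vis18}, and it underlies the work of Albritton-Bru\'e-Colombo \cite{AlbBruCol22}. There the background is self-similar and either the data or a force is singular. Our background is of a different type, as it must be by Theorem \ref{thm:uniq}.

Blowup by concentration of a static solution was constructed by Krieger-Schlag-Tataru \cite{KriSchTat08} for $d=2$ and by Ghoul-Ibrahim-Nguyen \cite{GhoIbrNgu18} for $d\geq7$, see also \cite{Kad26}. Like these authors we correct the concentrating profile by an iteration. Prescribing the singular behavior and solving away from it is the Fuchsian strategy of Kichenassamy-Littman \cite{KicLit93} and Killip-Vi\c san \cite{KilVis11}, which we apply on a timelike line. The solution $Q$ and its instability are discussed in \cite{JagKau83,BizChmTab00}.

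\subsection{Notation}
The open ball of radius $R$ about $0\in\R^d$ is $\B^d_R$. We set $\Box:=\partial_t^2-\Delta$ and $\mc H^j:=H^{j+1}(\R^n)\times H^j(\R^n)$. The norm and inner product of $L^2(\R^n)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. We write $D$ for $r\partial_r$, and likewise for $y\partial_y$ if the radial variable is called $y$. We fix an even smooth function $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. The relation $a\lesssim b$ means $a\leq Cb$. Such constants never depend on the parameter $\epsilon$.

\section{The Cauchy problem}

\subsection{Standard facts}
We have $F(u,x)=u^3\Phi(|x|^2u^2)$ with an entire function $\Phi$, so $F$ is smooth. We use the following classical results, see \cite{Hor97} and \cite[Section 2]{BieDonSch21}.

Data in $C_c^\infty$ launch a unique smooth solution of Eq.~\eqref{eq:u}. It propagates at unit speed and can be continued as long as it stays bounded. If it exists on a compact time interval, then so do the solutions for all smooth data in an $\mc H^n$-neighborhood that are supported in a given ball. They depend continuously on the data in $\mc H^j$ for each $j\geq n$.

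Away from the center we use $w:=r^\mu\psi$, which solves
\begin{equation}\label{eq:w}
(\partial_r^2-\partial_t^2)w=G(r,w):=\mu(\mu-1)\frac{w}{r^2}+r^{\mu-2}f(r^{-\mu}w).
\end{equation}
Note that
\begin{equation}\label{eq:Lip}
G(r,0)=0,\qquad|\partial_wG(r,w)|\leq Mr^{-2},\qquad M:=\mu(\mu+1).
\end{equation}
In one space dimension, a wave equation with a smooth and globally Lipschitz nonlinearity has global smooth solutions for smooth data. These depend smoothly on parameters. Here either $t$ or $r$ may serve as the evolution variable.

\subsection{A scattering criterion}
Let $\mc W:=W^{1,2n}(\R^n)\subset L^\infty(\R^n)$. For $n\geq5$, the Strichartz estimates \cite{KeeTao98} bound the $L^2_tL^{2n}_x$ norm of a free wave by the $\dot H^{(n-2)/2}\times\dot H^{(n-4)/2}$ norm of its data. With the energy estimate and Duhamel's formula this gives
\begin{equation}\label{eq:Str}
\|u\|_{L^2(I,\mc W)}+\|\partial u\|_{L^\infty(I,H^n)}\lesssim\|\partial u(t_1,\cdot)\|_{H^n}+\|\Box u\|_{L^1(I,H^n)}
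\end{equation}
for any interval $I\ni t_1$, if $u$ is smooth and compactly supported in space.

\begin{lemma}\label{lem:scatter}
For every $K>0$ there exists a $\delta>0$ such that the following holds. Let radial $C_c^\infty$ data be given at time $t_1$ and suppose that their free evolution $u_{\mathrm{lin}}$ satisfies
\[ \|\partial u_{\mathrm{lin}}(t_1,\cdot)\|_{H^n}<K,\qquad\|u_{\mathrm{lin}}\|_{L^2([t_1,\infty),\mc W)}<\delta. \]
Then the solution of Eq.~\eqref{eq:u} is smooth for all $t\geq t_1$ and scatters.
\end{lemma}

\begin{proof}
Let $v\in C_c^\infty(\R^n)$ be radial with $\|\nabla v\|_{H^n}\leq2K$. By the inequalities of H\"older, Sobolev, and Moser,
\[ \|v^3\|_{H^n}\lesssim\|v\|_{L^{2n/(n-2)}}\|v\|_{L^{2n}}^2+\|v\|_{\dot H^n}\|v\|_{L^\infty}^2\lesssim K\|v\|_{\mc W}^2. \]
The function $\Phi(|x|^2v^2)$ is bounded in the algebra $H^n(\B_2^n)$ in terms of $K$. For $|x|\geq1$ and $0\leq j\leq n$, the radial Sobolev inequality gives $|x||\nabla^jv(x)|\lesssim\|\nabla^{j+1}v\|$. Thus, the derivatives of $\Phi(|x|^2v^2)$ up to order $n$ are bounded there. It follows that
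\[ \|F(v,\cdot)\|_{H^n}\leq C_K\|v\|_{\mc W}^2. \]
Suppose that $\|\partial u\|_{L^\infty(I,H^n)}\leq2K$ and $\|u\|_{L^2(I,\mc W)}\leq2\delta$ on $I=[t_1,T]$. Then Eq.~\eqref{eq:Str} bounds the same two norms of $u-u_{\mathrm{lin}}$ by $C_K'\delta^2$. For small $\delta$ this improves both assumptions, so they hold throughout the lifespan. Hence $u$ is bounded and global. Finally, $\Box u\in L^1([t_1,\infty),H^n)$ implies scattering.
\end{proof}

By Eq.~\eqref{eq:Str}, the two inequalities in Lemma \ref{lem:scatter} are open conditions on the data in $\mc H^n$.

\section{Evolution in the radial direction}

\noindent We combine time and the parameter $\epsilon$ into the variable $z=(t,\epsilon)\in Z:=\R\times[-1,1]$ and set
\[ \alpha(z):=\chi(t)\,e^{1/|z|^2},\qquad z\neq0. \]
In this section we construct solutions of Eq.~\eqref{eq:psi} whose slope at the center is $\alpha$. We write Eq.~\eqref{eq:psi} as
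\[ \mc P(\psi):=r^2\partial_t^2\psi-D^2\psi-(d-2)D\psi+f(\psi)=0. \]

\subsection{The static solution}
We say that a smooth function $T$ \emph{decays} if there exists a $\gamma>0$ such that $|D^\ell T(y)|\leq C_\ell y^{-\gamma}$ for all $y\geq1$ and $\ell\geq0$. For $m\geq1$ let $\mc T_m$ be the space of odd functions $T\in C^\infty(\R)$ that decay and satisfy $T(y)=O(y^m)$ as $y\to0$.

\begin{lemma}\label{lem:Q}
There exists an odd $Q\in C^\infty(\R)$ with $Q'(0)=1$ and $D^2Q+(d-2)DQ=f(Q)$. The function $Q-\frac\pi2$ decays.
\end{lemma}

\begin{proof}
This is classical \cite{JagKau83}. Near $y=0$ we take $Q(y)=yq(y)$, where $q$ is the smooth radial solution of $\Delta q+F(q,\cdot)=0$ with $q(0)=1$. In the variable $\log y$ the equation is that of a damped pendulum, so $Q$ is global. The quantity $\frac12(DQ)^2-\mu\sin^2Q$ vanishes at $y=0$ and has $D$-derivative $-(d-2)(DQ)^2$. Hence $(Q,DQ)$ stays in a compact subset of $(0,\pi)\times\R$ for $y\geq1$. By LaSalle's principle it converges to $(\frac\pi2,0)$. The linearization at this point has the characteristic polynomial
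\begin{equation}\label{eq:char}
\rho^2+(d-2)\rho+d-1,
\end{equation}
whose roots have negative real parts. Thus, the convergence is exponential in $\log y$. Higher derivatives are estimated by differentiating the equation.
\end{proof}

We set
\[ W(y):=\frac{d-1-f'(Q(y))}{y^2}=4\mu\frac{\sin^2Q(y)}{y^2} \]
and also regard $W$ as a smooth radial function on $\R^n$.

\begin{lemma}\label{lem:ODE}
For $j,m\geq1$ and $S\in\mc T_m$ there exists a $T\in\mc T_m$ such that
\[ \left[(D+2j)^2+(d-2)(D+2j)-f'(Q)\right]T=S. \]
\end{lemma}

\begin{proof}
With $T=y^{1-2j}v$ the equation reads $v''+\frac{n-1}{y}v'+Wv=y^{2j-3}S$. The right-hand side is smooth, even, and $O(y^{2j-3+m})$. The Volterra equation
\[ v(y)=\int_0^ys^{1-n}\int_0^s\sigma^{n-1}\left[\sigma^{2j-3}S(\sigma)-W(\sigma)v(\sigma)\right]d\sigma\,ds \]
has a smooth even solution with $v(y)=O(y^{2j-1+m})$. So $T$ is smooth, odd, and $O(y^m)$.

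In the variable $\log y$, the equation for $T$ has an exponentially decaying source and exponentially convergent coefficients. The characteristic roots of the limiting equation are those of \eqref{eq:char}, shifted by $-2j$. Hence $T$ and $DT$ decay exponentially in $\log y$. Differentiating the equation gives the same rate for all $D^\ell T$.
\end{proof}

\subsection{An approximate solution}
Let $\psi_0(z,r):=Q(\alpha(z)r)$.

\begin{definition}
We denote by $\mc S$ the linear span of the functions
\begin{equation}\label{eq:S}
\frac{\partial_z^{\beta_1}\alpha}{\alpha}\cdots\frac{\partial_z^{\beta_m}\alpha}{\alpha}\,T(\alpha r),\qquad m\geq1,\quad|\beta_i|\geq1,\quad T\in\mc T_m.
\end{equation}
For $a\geq0$ we denote by $\mc O(a)$ the space of $\phi\in C^\infty(Z\times(0,1])$ that satisfy
\[ |\partial_z^\beta D^\ell\phi|\leq C_{\beta,\ell,\delta}\,r^{a-\delta} \]
for all $\beta$, $\ell$, and $\delta>0$. We set $\mc O(\infty):=\bigcap_a\mc O(a)$.
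\end{definition}

If $T(y)=y^m\widetilde T(y)$, the function \eqref{eq:S} equals $\partial_z^{\beta_1}\alpha\cdots\partial_z^{\beta_m}\alpha\,r^m\widetilde T(\alpha r)$. This defines it also where $\alpha=0$. Thus, the elements of $\mc S$ are smooth on $(Z\setminus\{0\})\times\R$, are odd in $r$, and vanish for $|t|\geq2$. The same representation shows that $\mc S$ is invariant under $\partial_z$, because $y^{m+1}\widetilde T'=DT-mT$ belongs to $\mc T_{m+1}$. Clearly, $\mc S$ is invariant under $D$ and contains the components of $\partial_z\psi_0$. Since $f$ is odd, we also have
\begin{equation}\label{eq:prod}
f^{(\ell)}(\psi_0)\,\phi_1\cdots\phi_\ell\in\mc S\qquad\text{for }\ell\geq1\text{ and }\phi_1,\dots,\phi_\ell\in\mc S.
\end{equation}
Finally, $\mc O(a)\mc O(b)\subset\mc O(a+b)$, and $f^{(\ell)}(\phi)\in\mc O(0)$ whenever $\phi\in\mc O(0)$.

\begin{lemma}\label{lem:S}
Extend $\psi_0$ by $\frac\pi2$, and the elements of $\mc S$ by $0$, to $\{z=0,\ r>0\}$. Then all these functions belong to $\mc O(0)$.
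\end{lemma}

\begin{proof}
For $|z|\geq\frac12$ there is nothing to prove, since $\alpha$ and its derivatives are bounded there. For $0<|z|\leq\frac12$, each quotient $\partial_z^\beta\alpha/\alpha$ is bounded by a power of $|z|^{-1}$, and hence by any positive power of $\alpha$. A function $T$ that is bounded and decays satisfies $|T(y)|\lesssim y^{-2\delta}$ for all $y>0$ if $\delta>0$ is small. Consequently, if $\phi\in\mc S$ or $\phi=\psi_0-\frac\pi2$, then
\[ |\partial_z^\beta D^\ell\phi|\lesssim\alpha^{\delta}(\alpha r)^{-2\delta}=\alpha^{-\delta}r^{-2\delta} \]
for all sufficiently small $\delta>0$. For $r>0$ the right-hand side vanishes to infinite order as $z\to0$. So the extension is smooth and obeys the required bounds.
\end{proof}

We now define $\psi_j\in\mc S$, $j\geq1$, recursively by
\begin{equation}\label{eq:rec}
\begin{split}
&\left[(D+2j)^2+(d-2)(D+2j)-f'(\psi_0)\right]\psi_j\\
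&\qquad=\partial_t^2\psi_{j-1}+\sum_{\ell=2}^j\frac{f^{(\ell)}(\psi_0)}{\ell!}\sum_{\substack{j_1+\dots+j_\ell=j\\ j_i\geq1}}\psi_{j_1}\cdots\psi_{j_\ell}.
\end{split}
\end{equation}
The right-hand side belongs to $\mc S$ by \eqref{eq:prod}, so Lemma \ref{lem:ODE} can be applied term by term. Let $\psi^J:=\sum_{j=0}^Jr^{2j}\psi_j$. Then $\psi^J-\psi_0\in\mc O(2)$. We expand $f$ about $\psi_0$ to order $J$ and use Eq.~\eqref{eq:rec} to cancel the terms with a factor $r^{2j}$, $j\leq J$. This gives
\begin{equation}\label{eq:resJ}
\mc P(\psi^J)\in\mc O(2J+2).
\end{equation}

Next, we sum the series by Borel's method. Let $b_j:=\chi(r/r_j)r^{2j}\psi_j$ with $0<r_j\leq2^{-j}$. By Lemma \ref{lem:S}, the $(z,r)$-derivatives of $b_j$ up to order $j$ are bounded by $C_j|r|^{j-1/2}$, where $C_j$ does not depend on $r_j$. Thus, we may choose $r_j$ so small that
\begin{equation}\label{eq:Borel}
|\partial_{z,r}^\beta b_j|\leq2^{-j}|r|^{j-1},\qquad|\beta|\leq j.
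\end{equation}
We set
\[ \psi_{\mathrm{app}}:=\psi_0+\sum_{j=1}^\infty b_j. \]
By \eqref{eq:Borel}, this function is smooth away from $(z,r)=(0,0)$. It is odd in $r$ and vanishes for $|t|\geq2$. We have $b_j\in\mc O(2j)$ and $b_j-r^{2j}\psi_j\in\mc O(\infty)$, and \eqref{eq:Borel} controls the tail of the series. Hence $\psi_{\mathrm{app}}-\psi^J\in\mc O(2J+2)$ for every $J$, and \eqref{eq:resJ} yields
\begin{equation}\label{eq:app}
\psi_{\mathrm{app}}-\psi_0\in\mc O(2),\qquad\mc P(\psi_{\mathrm{app}})\in\mc O(\infty).
\end{equation}

\subsection{The exact solution}

\begin{proposition}\label{prop:Psi}
There exists a function $\Psi$ on $Z\times\R$, odd in $r$ and smooth away from $(z,r)=(0,0)$, with the following properties.
\begin{enumerate}
\item For each $\epsilon$, $\Psi$ solves Eq.~\eqref{eq:psi} for $r>0$ and vanishes for $t\geq r+2$.
\item We have $\Psi-Q(\alpha r)\in\mc O(2)$. In particular, $\partial_r\Psi(z,0)=\alpha(z)$ for $z\neq0$, and $|\partial_t\Psi|+|\partial_r\Psi|\lesssim r^{-1}$ for $0<r\leq1$.
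\item For $0<|z|\leq\frac12$ and $|r|\leq1$, each derivative of $\Psi$ is bounded by a power of $\alpha$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $0<r\leq1$ we make the ansatz $\Psi=\psi_{\mathrm{app}}+r^{-\mu}v$. By Eq.~\eqref{eq:w} we need
\begin{equation}\label{eq:v}
(\partial_r^2-\partial_t^2)v=N(z,r,v)+e,
\end{equation}
where $e:=r^{\mu-2}\mc P(\psi_{\mathrm{app}})\in\mc O(\infty)$ and
\[ N(z,r,v):=G(r,r^\mu\psi_{\mathrm{app}}+v)-G(r,r^\mu\psi_{\mathrm{app}}). \]
We have $N(z,r,0)=0$ and $|\partial_vN|\leq Mr^{-2}$. For bounded $v$, each partial derivative of $N$ is bounded by a power of $r^{-1}$. Let
\[ \mc Kg(t,\epsilon,r):=\frac12\int_0^r\int_{t-r+s}^{t+r-s}g(t',\epsilon,s)\,dt'\,ds,\qquad|g|_a:=\sup_{Z\times(0,1]}r^{-a}|g|. \]
The operator $\mc K$ preserves $\mc O(\infty)$, commutes with $\partial_z$, and is a right inverse of $\partial_r^2-\partial_t^2$. Furthermore, $|\mc Kg|_a\leq\frac{1}{a(a-1)}|g|_{a-2}$ for $a>1$. We define $v_0:=0$ and
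\[ v_{i+1}:=\mc K\big(N(\cdot,\cdot,v_i)+e\big)\in\mc O(\infty). \]
For every $a>1$ with $a(a-1)\geq2M$, this iteration contracts in $|\cdot|_a$ by the factor $\frac12$. So $v_i$ converges to a limit $v$ in all these norms.

We claim that $\sup_i|\partial_z^\beta v_i|_a<\infty$ for all $\beta$ and all such $a$. We use induction on $|\beta|$. By the chain rule,
\[ \partial_z^\beta\big[N(z,r,v_i)\big]=\partial_vN(z,r,v_i)\,\partial_z^\beta v_i+R_i. \]
Since $N(z,r,0)=0$, the term $R_i$ is bounded by a power of $r^{-1}$ times a sum of nonempty products of functions $|\partial_z^{\beta'}v_i|$ with $|\beta'|<|\beta|$. The induction hypothesis holds for arbitrarily large $a$, so $\sup_i|R_i|_{a-2}<\infty$. Hence
\[ |\partial_z^\beta v_{i+1}|_a\leq\tfrac12|\partial_z^\beta v_i|_a+C_{\beta,a}, \]
which proves the claim. The corresponding bounds for derivatives involving $r$ follow from $|\partial_r\mc Kg|_{a-1}\leq\frac{1}{a-1}|g|_{a-2}$ and from $\partial_r^2v_{i+1}=\partial_t^2v_{i+1}+N(\cdot,\cdot,v_i)+e$. By the Arzel\`a-Ascoli theorem, $v\in\mc O(\infty)$, and $v$ solves Eq.~\eqref{eq:v}. All $v_i$, and hence $v$, vanish for $t\geq r+2$.

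The odd extension of $r^{-\mu}v$ is smooth on $Z\times[-1,1]$ with bounded derivatives. So (2) follows from \eqref{eq:app}, Lemma \ref{lem:S}, and the boundedness of $DQ$. Property (3) holds for $\psi_0$ and for each $b_j$, and by \eqref{eq:Borel} it holds for $\Psi$. Finally, we extend $\Psi$ to $r\geq1$ by solving Eq.~\eqref{eq:w} with $r$ as the evolution variable, which is possible by \eqref{eq:Lip}. Finite speed of propagation completes the proof of (1).
\end{proof}

\section{Background solutions of finite energy}

\noindent The solutions $\Psi$ need not have finite energy. However, they vanish for $t-r\geq2$. Cutting them off near $t-r=-2$ therefore leaves, at late times, an outgoing shell. We use this shell as Cauchy data and solve in both time directions. From now on we write
\[ \lambda=\lambda(t,\epsilon):=\exp\left(-\frac{1}{t^2+\epsilon^2}\right), \]
so that $\alpha=\lambda^{-1}$ for $|t|\leq1$.

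\begin{proposition}\label{prop:back}
There exist $t_1\geq1$ and radial functions $\bar u_\epsilon$ on $[-1,t_1]\times\R^n$, $|\epsilon|\leq1$, supported in a common ball, with the following properties.
\begin{enumerate}
\item Away from $(t,\epsilon,x)=(0,0,0)$, the function $\bar u_\epsilon(t,x)$ is smooth in all variables and solves Eq.~\eqref{eq:u}. For $|x|\leq1$ it equals $\Psi(t,\epsilon,|x|)/|x|$.
\item For $|t|,|\epsilon|\leq\frac14$, $(t,\epsilon)\neq0$, and all $x\in\R^n$,
\[ \left|\bar u_\epsilon(t,x)-\frac{Q(|x|/\lambda)}{|x|}\right|\lesssim1,\qquad|\partial_{t,x}^\beta\bar u_\epsilon(t,x)|\lesssim\lambda^{-C_\beta}. \]
\item All radial $C_c^\infty$ data in an $\mc H^n$-neighborhood of $\bar u_0[t_1]$ launch solutions that are smooth for $t\geq t_1$ and scatter.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w_\epsilon(t,r):=r^\mu\Psi(t,\epsilon,r)$. Fix a smooth function $\zeta=\zeta(t-r)$ that equals $1$ for $t-r\geq-2$ and $0$ for $t-r\leq-3$.

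\emph{Step 1: Bounds in the shell.} Let $p:=t-r$ and $q:=t+r$, and consider the strip $-3\leq p\leq2$, $q\geq4$. There $r\geq1$ is comparable to $q$ and
\[ 4\partial_p\partial_qw_0=-G(r,w_0). \]
Since $w_0$ vanishes for $p\geq2$, integration in $p$ and \eqref{eq:Lip} give $|\partial_qw_0|\lesssim q^{-2}\sup_p|w_0|$. By Gronwall's inequality, $w_0$ is bounded in the strip.

For bounded $w$ and $r\geq1$, all partial derivatives of $G$ are $O(r^{-2})$. Suppose that the derivatives of $w_0$ up to order $j$ are bounded. Then those of $\partial_p\partial_qw_0$ up to order $j$ are $O(q^{-2})$. Integrating in $p$ from $p=2$, we find the same for $\partial_qw_0$. Integrating in $q$, we find that $\partial_p^{j+1}w_0$ is bounded. By induction, all derivatives of $w_0$ are bounded in the strip and all derivatives of $\partial_qw_0$ are $O(q^{-2})$.

\emph{Step 2: Choice of $t_1$.} For large $t$ let $\widehat u:=r^{-(n-1)/2}\zeta w_0$ with $r=|x|$. This function is supported in $t-2\leq r\leq t+3$ and
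\[ r^{(n-1)/2}\,\Box\widehat u=-\zeta G(r,w_0)+4\zeta'\partial_qw_0+\frac{(n-1)(n-3)}{4r^2}\zeta w_0. \]
By Step 1,
\[ \|\partial\widehat u(t,\cdot)\|_{H^n}\lesssim1,\qquad\|\Box\widehat u(t,\cdot)\|_{H^n}\lesssim t^{-2},\qquad\|\widehat u(t,\cdot)\|_{\mc W}\lesssim t^{-\frac{(n-1)^2}{2n}}\leq t^{-1}. \]
Let $u_{\mathrm{lin}}$ be the free wave with data $\widehat u[t_1]$. Applying Eq.~\eqref{eq:Str} to $\widehat u-u_{\mathrm{lin}}$, we see that $\|u_{\mathrm{lin}}\|_{L^2([t_1,\infty),\mc W)}\to0$ as $t_1\to\infty$. We fix $t_1$ so large that $\widehat u[t_1]$ satisfies the hypotheses of Lemma \ref{lem:scatter}.

\emph{Step 3: Backward evolution.} We seek a solution of Eq.~\eqref{eq:w} for $-1\leq t\leq t_1$ of the form $\zeta w_\epsilon+v$, where $v$ has zero data at $t_1$. This means that
\[ (\partial_r^2-\partial_t^2)v=\big[G(r,\zeta w_\epsilon+v)-G(r,\zeta w_\epsilon)\big]+e_\epsilon, \]
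where $e_\epsilon:=G(r,\zeta w_\epsilon)-(\partial_r^2-\partial_t^2)(\zeta w_\epsilon)$ is supported in $-3\leq t-r\leq-2$. We multiply the bracket by $1-\chi(4r)$ and extend the right-hand side by zero to $r\leq0$. The resulting equation has a smooth, globally Lipschitz nonlinearity. So it has a solution $v$ on $[-1,t_1]\times\R$ that is smooth in $(t,\epsilon,r)$. By finite speed of propagation, $v$ vanishes for $r\leq t+2$ and for $r\geq2t_1+4$. In particular, $v=0$ for $r\leq1$, and the factor $1-\chi(4r)$ has no effect.

We set $\bar u_\epsilon:=r^{-(n-1)/2}(\zeta w_\epsilon+v)$ and note that $\frac{n-1}{2}=\mu+1$. Since $\Psi$ is odd in $r$, the function $\Psi(z,|x|)/|x|$ is smooth for $z\neq0$. Each of its derivatives is controlled by finitely many derivatives of $\Psi$. Thus, (1) and (2) follow from Proposition \ref{prop:Psi} for $|x|\leq1$, and from smoothness and compact support for $|x|\geq1$. Finally, $\bar u_0[t_1]=\widehat u[t_1]$, so (3) follows from Step 2.
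\end{proof}

\section{Unstable perturbations of the background}

\subsection{The linearized operator}
Let $H:=-\Delta-W$, acting on radial functions in $L^2(\R^n)$. The next lemma is the only place where we need $d\leq6$.

\begin{lemma}\label{lem:H}
The negative spectrum of $H$ consists of infinitely many simple eigenvalues $-\kappa_i^2$, where $\kappa_1>\kappa_2>\dots>0$. The real normalized eigenfunctions $Y_i$ are Schwartz functions.
\end{lemma}

\begin{proof}
The potential $W$ is smooth, has bounded derivatives, and tends to zero at infinity. So the essential spectrum is $[0,\infty)$, and eigenfunctions with negative eigenvalues decay exponentially, together with their derivatives. The eigenvalues are simple because a regular radial solution is determined by its value at $0$.

By Lemma \ref{lem:Q}, $|y|^2W(y)\to2(d-1)$ as $|y|\to\infty$. For $3\leq d\leq6$ this limit exceeds $d^2/4$, the sharp constant in Hardy's inequality on $\R^n$. Hence there exists a radial $g\in C_c^\infty(\R^n\setminus\{0\})$ with $\|\nabla g\|^2<2(d-1)\||y|^{-1}g\|^2$. The form of $H$ is then negative on $g(\cdot/R)$ for all large $R$. Infinitely many of these functions have disjoint supports, and the min-max principle finishes the proof.
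\end{proof}

We fix $k\in\N$. Let $0<\epsilon\leq\tau\leq\frac14$ and $|t|\leq\tau$. The function $\bar u_\epsilon+\varphi$ solves Eq.~\eqref{eq:u} if and only if
\begin{equation}\label{eq:phi}
\Box\varphi=V(t,x,\varphi)\varphi,\qquad V(t,x,s):=4\mu\int_0^1\frac{\sin^2\big(|x|(\bar u_\epsilon(t,x)+\theta s)\big)}{|x|^2}\,d\theta.
\end{equation}
We have $|\sin^2a-\sin^2b|\leq|a-b|(|a|+|b|)$ and $|Q(y)|\lesssim|y|$. Therefore, Proposition \ref{prop:back}(2) gives
\begin{equation}\label{eq:V}
|\lambda^2V(t,x,s)-W(x/\lambda)|\lesssim\lambda\qquad\text{for }|s|\leq1.
\end{equation}
We first study the truncated equation
\begin{equation}\label{eq:trunc}
\Box\varphi=V\big(t,x,\max\{-1,\min\{\varphi,1\}\}\big)\varphi.
\end{equation}
Since $|\partial_u^2F|\lesssim|u|$, its right-hand side is globally Lipschitz in $\varphi$ for fixed $\epsilon>0$, uniformly in $(t,x)$. So Eq.~\eqref{eq:trunc} is well-posed on $[-\tau,\tau]$ for all radial data in $\mc H^0$.

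\subsection{An invariant cone}
We set
\[ H_\lambda:=-\lambda^2\Delta-W(\cdot/\lambda),\qquad Y_i^\lambda:=\lambda^{-n/2}Y_i(\cdot/\lambda). \]
Then $H_\lambda$ is unitarily equivalent to $H$ and $H_\lambda Y_i^\lambda=-\kappa_i^2Y_i^\lambda$. A superscript $\perp$ denotes the projection onto the orthogonal complement of $Y_1^\lambda,\dots,Y_k^\lambda$. For a radial solution $\varphi$ of Eq.~\eqref{eq:trunc} we put $g=(g_1,g_2):=(\varphi,\lambda\partial_t\varphi)$ and define
\begin{align*}
a_i^\pm&:=\langle g_2\pm\kappa_ig_1,Y_i^\lambda\rangle,\qquad i=1,\dots,k,\\
A&:=|a^+|^2,\\
B&:=|a^-|^2+\|g_2^\perp\|^2+\langle(H_\lambda+2\kappa_{k+1}^2)g_1^\perp,g_1^\perp\rangle.
\end{align*}
On the orthogonal complement we have $H_\lambda\geq-\kappa_{k+1}^2$. As $W$ is bounded, $A+B$ is comparable to
\[ \|g\|_\lambda^2:=\|g_1\|^2+\|\lambda\nabla g_1\|^2+\|g_2\|^2, \]
with constants that depend only on $d$ and $k$.

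\begin{lemma}\label{lem:cone}
If $\tau$ is sufficiently small, the following holds for all $0<\epsilon\leq\tau$. If $B<A$ at $t=-\tau$, then $B<A$ and $\lambda\partial_tA\geq\kappa_kA$ on $[-\tau,\tau]$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the supremum of $\lambda+|\partial_t\lambda|$ over $|t|\leq\tau$, $0<\epsilon\leq\tau$. Then $\sigma\to0$ as $\tau\to0$. By \eqref{eq:V}, Eq.~\eqref{eq:trunc} takes the form
\[ \lambda\partial_tg_1=g_2,\qquad\lambda\partial_tg_2=-H_\lambda g_1+h,\qquad\|h\|\lesssim\sigma\|g\|_\lambda. \]
Since $h$ is continuous in $t$ with values in $L^2$, the energy identity is available and justifies the following computation.

If we ignore $h$ and the dependence of $H_\lambda$ and $Y_i^\lambda$ on $t$, we obtain $\lambda\partial_ta_i^\pm=\pm\kappa_ia_i^\pm$ and
\[ \lambda\partial_t\left(B-|a^-|^2\right)=4\kappa_{k+1}^2\langle g_1^\perp,g_2^\perp\rangle\leq2\kappa_{k+1}\left(\kappa_{k+1}^2\|g_1^\perp\|^2+\|g_2^\perp\|^2\right)\leq2\kappa_{k+1}B. \]
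The term $h$ contributes $O(\sigma\|g\|_\lambda^2)$ to $\lambda\partial_tA$ and $\lambda\partial_tB$. To estimate the other omitted terms, note that $A$ and $B$ are linear combinations of $\|g_1\|^2$, $\|g_2\|^2$, $\langle H_\lambda g_1,g_1\rangle$, and products of two numbers $\langle g_\ell,Y_i^\lambda\rangle$. We have $\|\lambda\partial_\lambda Y_i^\lambda\|\lesssim1$ and
\[ \lambda\partial_\lambda H_\lambda=-2\lambda^2\Delta+(DW)(\cdot/\lambda), \]
where $DW$ is bounded. So these terms are $O(|\partial_t\lambda|\|g\|_\lambda^2)$. In summary,
\[ \lambda\partial_tA\geq2\kappa_kA-C\sigma(A+B),\qquad\lambda\partial_tB\leq2\kappa_{k+1}B+C\sigma(A+B), \]
where $C$ is independent of $\tau$.

We choose $\tau$ so small that $2C\sigma<\kappa_k-\kappa_{k+1}$. As long as $B\leq A$, we then have $\lambda\partial_tA\geq\kappa_kA$, so $A$ stays positive. At a first time with $A=B$ we would have
\[ \lambda\partial_t(A-B)\geq\big(2(\kappa_k-\kappa_{k+1})-4C\sigma\big)A>0, \]
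which is impossible.
\end{proof}

\subsection{Prescribing the unstable components}
The total amplification between the times $t$ and $\tau$ is measured by
\[ \Gamma_\epsilon(t):=\int_t^\tau\frac{dt'}{\lambda(t',\epsilon)}. \]

\begin{proposition}\label{prop:pert}
There exist $\tau,\eta_0,c>0$ such that the following holds. For all $0<\epsilon\leq\tau$ and $\eta\in\R^k$ with $|\eta|<\eta_0$, Eq.~\eqref{eq:phi} has a smooth radial solution $\varphi_\epsilon$ on $[-\tau,\tau]\times\R^n$, supported in $|x|\leq3$, with $a^+(\tau)=\eta$ and
\begin{equation}\label{eq:flat}
|\partial_{t,x}^\beta\varphi_\epsilon(t,x)|\leq C_\beta|\eta|e^{-c\Gamma_\epsilon(t)}
\end{equation}
for all $\beta$. The constants $C_\beta$ are independent of $\epsilon$ and $\eta$.
\end{proposition}

\begin{proof}
\emph{Step 1: Shooting.} For $\xi\in\R^k$ we solve Eq.~\eqref{eq:trunc} with the data
\[ g(-\tau)=\chi(|x|)\sum_{i=1}^k\frac{\xi_i}{2}\left(\kappa_i^{-1}Y_i^\lambda,Y_i^\lambda\right),\qquad\lambda=\lambda(-\tau,\epsilon). \]
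Without the cut-off we would have $a^+(-\tau)=\xi$ and $B(-\tau)=0$. Since $\lambda(-\tau,\epsilon)\leq e^{-1/(2\tau^2)}$, the cut-off changes $g(-\tau)$ by $o(1)|\xi|$ in $\|\cdot\|_\lambda$ as $\tau\to0$. We fix $\tau$ so small that Lemma \ref{lem:cone} applies, $|a^+(-\tau)-\xi|\leq\frac12|\xi|$, and $B(-\tau)<A(-\tau)$ for $\xi\neq0$. From now on constants may depend on $\tau$.

The maps $\xi\mapsto a^+(t)$, $|t|\leq\tau$, form a homotopy that starts at a linear isomorphism. By Lemma \ref{lem:cone}, $|a^+(t)|\geq\frac12|\xi|$. Hence the value $\eta$ is never attained on the sphere $|\xi|=2|\eta|+1$. By the homotopy invariance of the Brouwer degree, there exists a $\xi$ with $a^+(\tau)=\eta$. We call the corresponding solution $\varphi_\epsilon$. Integrating the inequality in Lemma \ref{lem:cone}, we find
\begin{equation}\label{eq:low}
\|g(t)\|_\lambda\lesssim|\eta|e^{-\kappa_k\Gamma_\epsilon(t)/2},\qquad|\xi|\leq2|\eta|e^{-\kappa_k\Gamma_\epsilon(-\tau)/2}.
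\end{equation}

\emph{Step 2: Powers of $\lambda$ are harmless.} For every $\delta>0$ we have
\[ |\partial_t\log\lambda|\leq2(t^2+\epsilon^2)^{-3/2}\leq\delta\lambda^{-1}+C_\delta. \]
We integrate this from $t$ to $\tau$ and use $\lambda(\tau,\epsilon)\geq e^{-1/\tau^2}$. As $\delta$ is arbitrary, we obtain
\begin{equation}\label{eq:absorb}
\lambda(t,\epsilon)^{-L}\leq C_{L,\delta}\,e^{\delta\Gamma_\epsilon(t)}\qquad\text{for all }L,\delta>0.
\end{equation}

\emph{Step 3: Higher regularity.} We claim that for all $j\geq0$ and $0<c<\kappa_k/2$,
\begin{equation}\label{eq:high}
\|\varphi_\epsilon[t]\|_{\mc H^j}\leq C_{j,c}|\eta|e^{-c\Gamma_\epsilon(t)}.
\end{equation}
At $t=-\tau$ this follows from $\|\varphi_\epsilon[-\tau]\|_{\mc H^j}\lesssim\lambda^{-j-1}|\xi|$, \eqref{eq:low}, and \eqref{eq:absorb}. In particular, $|\varphi_\epsilon(-\tau,\cdot)|<1$ if $\eta_0$ is small. Let $I\subset[-\tau,\tau]$ be the maximal interval starting at $-\tau$ on which the solution of Eq.~\eqref{eq:phi} with these data is smooth and has modulus less than $1$. On $I$ it coincides with $\varphi_\epsilon$ and is supported in $|x|\leq3$.

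For $j=0$, \eqref{eq:high} follows from \eqref{eq:low} and \eqref{eq:absorb}. For $j\geq1$ and $t\in I$, Moser's inequality and Proposition \ref{prop:back}(2) give
\[ \|V(t,\cdot,\varphi_\epsilon)\varphi_\epsilon\|_{H^j}\lesssim\lambda^{-L_j}\|\varphi_\epsilon(t,\cdot)\|_{H^j} \]
for some $L_j$. The energy estimate for the free wave equation yields
\[ \|\varphi_\epsilon[t]\|_{\mc H^j}\lesssim\|\varphi_\epsilon[-\tau]\|_{\mc H^j}+\int_{-\tau}^t\lambda(t',\epsilon)^{-L_j}\|\varphi_\epsilon[t']\|_{\mc H^{j-1}}\,dt'. \]
We insert \eqref{eq:high} for $j-1$ with a constant $c'\in(c,\kappa_k/2)$ and use \eqref{eq:absorb} with $\delta=c'-c$. Since $\Gamma_\epsilon$ is decreasing, this proves \eqref{eq:high} on $I$ by induction.

By Sobolev embedding, $|\varphi_\epsilon|\leq\frac12$ on $I$ if $\eta_0$ is small, independently of $\epsilon$. The continuation criterion then shows that $I=[-\tau,\tau]$. This gives \eqref{eq:flat} for all derivatives with at most one $\partial_t$. The others are obtained inductively by differentiating Eq.~\eqref{eq:phi}. Every resulting term contains a factor $\varphi_\epsilon$ or one of its derivatives, and the powers of $\lambda^{-1}$ are absorbed by \eqref{eq:absorb}.
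\end{proof}

\section{Proof of the main result}

\noindent Let $(u_0,u_1):=\bar u_0[-1]$, with $\bar u_0$ from Proposition \ref{prop:back}. These data are smooth, radial, compactly supported, and independent of $k$. For $t<0$ their evolution is $\bar u_0$. So part (1) of Theorem \ref{thm:main} follows from Proposition \ref{prop:Psi}(2). For part (2), we fix $k$ and take $\tau$, $\eta$, and $\varphi_\epsilon$ as in Proposition \ref{prop:pert}.

\subsection{The limit near the singularity}
By \eqref{eq:flat} and the Arzel\`a-Ascoli theorem, there exists a sequence $\epsilon_j\to0$ such that $\varphi_{\epsilon_j}$ converges to a function $\varphi$ in $C^\infty([-\tau,\tau]\times\R^n)$. For $t\leq0$, monotone convergence gives
\[ \Gamma_\epsilon(t)\geq\Gamma_\epsilon(0)\to\int_0^\tau e^{1/s^2}ds=\infty\qquad\text{as }\epsilon\to0. \]
Hence $\varphi=0$ for $t\leq0$. For $|t|\leq\tau$ we set
\[ u^{(j)}:=\bar u_{\epsilon_j}+\varphi_{\epsilon_j},\qquad u:=\bar u_0+\varphi. \]
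Each $u^{(j)}$ is a smooth solution of Eq.~\eqref{eq:u}. By Proposition \ref{prop:back}(1), $u^{(j)}\to u$ in $C^\infty_{\mathrm{loc}}$ away from the origin, so $u$ is a smooth solution there.

\subsection{Extension to all times}
We have $u^{(j)}[-\tau]\to\bar u_0[-\tau]$ in $C^\infty$, with supports in a common ball. For large $j$, continuous dependence shows that $u^{(j)}$ extends to $[-1,-\tau]$ and converges there to $\bar u_0$ in $C^\infty$. Accordingly, we set $u:=\bar u_0$ on this interval.

By \eqref{eq:flat}, we have $\|u[\tau]-\bar u_0[\tau]\|_{\mc H^n}\lesssim|\eta|$, and $u^{(j)}[\tau]\to u[\tau]$ in $C^\infty$. The solution $\bar u_0$ is smooth on $[\tau,t_1]\times\R^n$. We decrease $\eta_0$ if necessary. Then $u$, and $u^{(j)}$ for large $j$, extend smoothly to $[\tau,t_1]$, and their data at $t_1$ lie in the neighborhood from Proposition \ref{prop:back}(3). Consequently, they are smooth for all $t\geq\tau$ and scatter. Continuous dependence yields $u^{(j)}\to u$ in $C^\infty_{\mathrm{loc}}(\Omega)$.

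By Proposition \ref{prop:Psi}(2) and \eqref{eq:flat}, we have $|\partial U^{(j)}|+|\partial U|\lesssim|x|^{-1}$ for $|t|\leq\tau$ and $|x|\leq1$, uniformly in $j$. So the energy of these maps in $\B_\rho^d$ is $O(\rho^{d-2})$ for $|t|\leq\tau$. Together with the smooth convergence away from the origin and the common bound on the supports, this gives the convergence in the energy norm required in Definition \ref{def:adm}. Thus, $u\in\mc U$.

\subsection{Conclusion}
Let $\lambda_*:=\lambda(\tau,0)$ and
\[ \Lambda(v_0,v_1):=\big(\langle\lambda_*v_1+\kappa_iv_0,Y_i^{\lambda_*}\rangle\big)_{i=1}^k. \]
Since $\lambda(\tau,\epsilon_j)\to\lambda_*>0$, the condition $a^+(\tau)=\eta$ passes to the limit and gives
\[ \Lambda u[\tau]=\Lambda\bar u_0[\tau]+\eta. \]
As $\eta$ is an arbitrary point of $\B^k_{\eta_0}$, Theorem \ref{thm:main} is proved. \qed

\appendix

\section{Proof of Theorem \ref{thm:uniq}}

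\noindent Let $\psi$ and $\widetilde\psi$ be the angles of $U$ and $\widetilde U$, chosen to coincide for $r\geq t$. We set $\omega:=\widetilde\psi-\psi$ and extend it by zero to all $t\leq r$. Then $\omega$ is smooth for $r>0$ and $t\leq1$. Let
\[ X(t):=\int_0^t\left[(\partial_t\omega)^2+(\partial_r\omega)^2\right]r^{d-1}dr. \]
We show that $X$ vanishes to infinite order at $t=0$ but grows at most polynomially.

\emph{Step 1: Inward evolution.} By \eqref{eq:Lip}, the function $v:=r^\mu\omega$ satisfies
\[ |(\partial_r^2-\partial_t^2)v|\leq Mr^{-2}|v|. \]
Let $0<s\leq\frac14$ and $L\in\N$. Since $v$ is smooth across the cone, its Cauchy data on the line $r=\frac12$ are $O(s^L)$ for $t\leq\frac12+s$. For $0<r\leq\frac12$ let $m(r):=\sup_{t\leq r+s}|v(t,r)|$. We apply d'Alembert's formula in the direction of decreasing $r$. The domain of dependence of a point with $t-r\leq s$ consists of points with the same property. Hence
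\[ m(r)\leq C_Ls^L+M\int_r^{1/2}(r'-r)\frac{m(r')}{r'^2}\,dr'\leq C_Ls^L+M\int_r^{1/2}\frac{m(r')}{r'}\,dr'. \]
Gronwall's inequality gives $m(r)\lesssim s^Lr^{-M}$. Integrating along characteristics, we then obtain $|\partial_tv|+|\partial_rv|\lesssim s^Lr^{-M-1}$ for $t-r\leq s$. As $L$ is arbitrary, it follows that for all $K,L\in\N$,
\begin{equation}\label{eq:annulus}
\sup_{s^K\leq r\leq s}\big(|\omega|+|\partial_t\omega|+|\partial_r\omega|\big)(s,r)\lesssim s^L.
\end{equation}

\emph{Step 2: The energy near the center.} By \eqref{eq:annulus}, the energies of $U$ and $\widetilde U$ in the annulus $s^K\leq|x|\leq s$ at time $s$ differ by $O(s^L)$ for every $L$. The energy of $U$ in $\B^d_{s^K}$ is $O(s^{Kd-2})$. By the first hypothesis of the theorem, the same bound holds for $\widetilde U$. Using \eqref{eq:annulus} once more, we conclude that
\begin{equation}\label{eq:Xflat}
X(s)\lesssim s^{Kd-2}\qquad\text{for every }K\in\N.
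\end{equation}

\emph{Step 3: Relative energy.} Let
\begin{align*}
P&:=\mu\sin^2(\psi+\omega)-\mu\sin^2\psi-f(\psi)\omega\\
&\phantom{:}=\mu\cos(2\psi)\sin^2\omega+\mu\sin(2\psi)\left(\tfrac12\sin(2\omega)-\omega\right).
\end{align*}
The gradient bound for $U$ implies $|\sin\psi|\lesssim r/t$ for $r\leq t$. Therefore, for every $\delta>0$,
\[ |P|\lesssim\omega^2,\qquad\frac{P}{r^2}\geq-C\frac{|\sin\psi|\,\omega^2}{r^2}\geq-\delta\frac{\omega^2}{r^2}-C_\delta\frac{\omega^2}{t^2}. \]
Since $\omega(t,\cdot)$ is supported in $r\leq t$, Hardy's inequality yields
\[ t^{-2}\int_0^t\omega^2r^{d-1}dr\leq\int_0^t\omega^2r^{d-3}dr\lesssim X(t). \]
Thus, if $C_0$ is large, the quantity
\[ E(t):=\tfrac12X(t)+\int_0^tP\,r^{d-3}dr+C_0t^{-2}\int_0^t\omega^2r^{d-1}dr \]
is comparable to $X(t)$. By Eq.~\eqref{eq:psi}, the derivative of the sum of the first two terms equals
\[ \int_0^t\partial_t\psi\left[f(\psi+\omega)-f(\psi)-f'(\psi)\omega\right]r^{d-3}dr=O\big(t^{-1}X(t)\big). \]
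The derivative of the third term obeys the same bound. Hence $E'\leq Ct^{-1}E$, and $E(t)\leq(t/s)^CE(s)$ for $0<s\leq t\leq1$. We let $s\to0$ and use \eqref{eq:Xflat} with $K$ large. This gives $E=0$ and thus $\omega=0$. \qed

\end{document}
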